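\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EG}{\underline{E}\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Mat}{\mathbf{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Vanishing of higher $\rho$-invariants]{The higher $\rho$-invariant of a homotopy equivalence vanishes in the universal analytic surgery group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the higher $\rho$-invariant of an oriented homotopy equivalence, as defined by Higson and Roe, vanishes in the analytic surgery group of the classifying space for proper actions. This holds integrally, for the maximal completion, and for every finitely generated group. We deduce it from a theorem on algebraic crossed products: the signature of a nonsingular Hermitian form always lies in the image of the maximal Baum--Connes assembly map. As applications, the $K$-homology class of the signature operator over the classifying space is homotopy invariant away from the prime $2$, and relative $\eta$-invariants are homotopy invariant for all torsion-free groups.
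\end{abstract}

\maketitle

\section*{Introduction}

Higson and Roe \cite{HR1,HR2,HR3} attach to an orientation preserving homotopy equivalence $f:M'\to M$ a class $\rho(f)$ in their analytic surgery group. Deeley and Goffeng \cite{DG3} describe this group by geometric cycles and construct a delocalized Chern character on it, with a view to extracting invariants from the surgery exact sequence. The present paper shows that, once $\rho(f)$ is pushed to the classifying space of the fundamental group, all that remains of it is due to finite subgroups. There are two main results.

\begin{theorem*}
Let $\Gamma$ be a finitely generated group, $f:M'\to M$ an orientation preserving homotopy equivalence of closed oriented smooth $n$-manifolds, and $\tilde M\to M$ a $\Gamma$-covering. Then $\rho(f)$ lies in the kernel of
$$K_{n+1}(D^*(\tilde M)^\Gamma)\longrightarrow \mathcal S_{n+1}(\Gamma):=\varinjlim_{Z\subseteq \EG}K_{n+1}(D^*(Z)^\Gamma).$$
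\end{theorem*}

Here $Z$ runs over the cocompact subcomplexes of the classifying space for proper actions, and the completions may be maximal or reduced. The group $\mathcal S_*(\Gamma)$ is the relative term of the Baum--Connes assembly map. This result is Theorem \ref{mainrho} below. It rests on the following statement, which is Theorem \ref{mainsgn}.

\begin{theorem*}
Let $\Gamma$ be a finitely generated group and $N$ a separable unital $\Gamma$-$C^*$-algebra. Let $A$ be a Hermitian matrix which is invertible over the algebraic crossed product $N[\Gamma]$. Then the class of the positive spectral projection of $A$ lies in the image of
$$\mu_N:K_0^\Gamma(\EG;N)\longrightarrow K_0(N\rtimes_{\max}\Gamma).$$
\end{theorem*}

Two consequences are derived in Section \ref{secappl}. First, the class of the signature operator in $K_n^\Gamma(\EG)[\frac12]$ is an oriented homotopy invariant. This is the integral form, at odd primes, of Novikov's conjecture on higher signatures. Second, the Atiyah--Patodi--Singer $\rho$-invariants are oriented homotopy invariants whenever $\Gamma$ is torsion-free, as conjectured by Weinberger \cite{We}.

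Earlier results of this kind assume an isomorphism or injectivity conjecture. The first theorem is trivial when the assembly map is bijective. Under this hypothesis for the maximal completion, Keswani \cite{Ke} proved the invariance of relative $\eta$-invariants; other proofs are in \cite{PS1,HReta,DG2}. Weinberger \cite{We} assumed the isomorphism conjecture in $L$-theory. The invariance of the $K$-homology class follows from injectivity of assembly, known for large classes of groups \cite{Ka,STY}. The analytic hypotheses are false in general. Maximal assembly is not onto for infinite Kazhdan groups, and according to \cite{OA1,OA2} reduced assembly can fail to be surjective or injective. Our theorems say that homotopy equivalences do not detect these failures. The unconditional results closest in spirit are the proofs of the Bass and $\ell^1$-Bass conjectures in \cite{OA3,OA4}, which concern traces of idempotents. None of \cite{OA1,OA2,OA3,OA4} is used below.

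To prove the second theorem we show that the projection dies once the coefficients are enlarged by the Clifford algebra of $\ell^2(\Gamma)$. We replace the trivial representation by the de Rham complex of a contractible space of paths in $\Gamma$. The sum of the differential and a homotopy operator is then deformed to Clifford multiplication by a unit vector $u(y)\in\ell^2(\Gamma)$, which depends equivariantly on the path $y$. The errors must be small in all form degrees at once. On paths that stay mostly within distance $R$ of the identity, repeated smoothing gives a map $u$ whose derivative has nuclear norm $O(R^2)$. The other paths are damped at rate $rR$ by a Witten deformation of strength $r$, at a cost $O(r^{3/2})$ in equivariance. Both errors are small compared with $rR$ when $r^{1/2}\ll R\ll r$.

Several ingredients have a history. Step functions as a model for $E\Gamma$ appear in \cite{Se}. The smoothing map is modelled on \cite{Gr,BCG}, and the deformation is that of \cite{Wi}. Homotopies through non-unitary Banach representations were introduced by Lafforgue \cite{La}, and almost flat twists of signatures go back to \cite{CGM,HS}. We make our complex Hermitian by the multiplicative hyperbolic form, as in \cite{BL}. The role of the Clifford algebra comes from \cite{HKT,HK}. Viewing the surgery group as the $K$-theory of a crossed product follows ideas in \cite{MN,Ni}.

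Section \ref{secprel} contains background and two reductions. The path space and its estimates occupy Section \ref{sechist}. The two theorems are proved in Sections \ref{secsgn} and \ref{secrho}. Applications are given in Section \ref{secappl}, and Section \ref{secout} records what is left open.

\section{Preliminaries}
\label{secprel}

Throughout, $\Gamma$ is a finitely generated group with identity $e$ and word length $|\cdot|$. We may assume that it is infinite. Completions and crossed products are maximal; the reduced statements follow by applying the canonical quotient maps. Commutators are graded, and grading automorphisms are denoted by $\alpha$.

\subsection{Assembly and the analytic surgery group}

Let $Z$ be a proper cocompact $\Gamma$-complex, with an ample equivariant $Z$-module having $\ell^2(\Gamma)$ as a tensor factor. We write $D[Z]$ for the $*$-algebra of invariant pseudo-local operators of finite propagation, and $D^*(Z)^\Gamma$ for its completion. In the limit over $Z\subseteq\EG$, the analytic surgery exact sequence becomes
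$$\cdots\to K_*^\Gamma(\EG)\xrightarrow{\mu}K_*(C^*(\Gamma))\to\mathcal S_*(\Gamma)\to K_{*-1}^\Gamma(\EG)\to\cdots.$$
We use two standard facts about a separable $\Gamma$-$C^*$-algebra $N$. The map $\mu_N$ is bijective if $N$ is proper, also in the graded case \cite{GHT,HG}. Its domain vanishes if $K_*(N\rtimes\Gamma_0)=0$ for all finite subgroups $\Gamma_0$, by induction over the cells of $\EG$.

\subsection{Signatures and higher $\rho$-invariants}

Put $J=\operatorname{diag}(1_k,-1_k)$. If $U$ is invertible and $U^*JU=J$, uniqueness of the polar decomposition shows that $J|U|J=|U|^{-1}$ and that $U|U|^{-1}$ commutes with $J$. We write $U|U|^{-1}=U_+\oplus U_-$.

\begin{define}
Let $\mathcal R$ be a dense unital $*$-subalgebra of a $C^*$-algebra $\overline{\mathcal R}$. An \emph{even cycle} over $\mathcal R$ is a Hermitian $A\in GL_k(\mathcal R)$. An \emph{odd cycle} is a matrix $U\in GL_{2k}(\mathcal R)$ with $U^*JU=J$. Their signatures are
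$$\sgn A=[\chi_+(A)]-[\chi_+(-A)]\in K_0(\overline{\mathcal R}),\qquad \sgn U=[U_+]-[U_-]\in K_1(\overline{\mathcal R}),$$
where $\chi_+$ is the characteristic function of $(0,\infty)$.
\end{define}

The next lemma is all that the main theorem uses about $\rho(f)$.

\begin{lemma}
\label{rhocycle}
The class $\rho(f)\in K_{n+1}(D^*(\tilde M)^\Gamma)$ is the signature of a cycle over $D[\tilde M]$.
\end{lemma}

\begin{proof}
We recall the construction of \cite{HR2,HR3}. Give $M'\times[1,\infty)$ and $M\times[1,\infty)$ conical metrics, join them along $f$, and triangulate with bounded geometry. The $\ell^2$-chains of the $\Gamma$-covering form an $(n+1)$-dimensional Poincar\'e complex. Its differential, its duality map, a homotopy inverse of the latter and the chain homotopies are geometrically controlled. That is, they are invariant matrices with bounded entries, supported within bounded distance of the diagonal.

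Let $C_0(\tilde M)$ act through the projection to $\tilde M$. A geometrically controlled matrix has finite propagation over $\tilde M$. Its commutator with a function in $C_c(\tilde M)$ has boundedly many entries in each row and column, and these tend to zero at infinity because the metric is conical. So the commutator is compact. We obtain a Poincar\'e complex over $D[\tilde M]$, and $\rho(f)$ is its signature in the sense of \cite{HR1}.

Choose an $\tilde M$-module of infinite multiplicity containing the chain modules. These are then stably free, and all nonzero finitely generated free modules are isomorphic. By algebraic surgery \cite{Ra}, the complex is cobordant to a nonsingular form if $n+1$ is even, and to a formation if $n+1$ is odd. After stabilizing, and multiplying skew-Hermitian forms by $i$, the form is an even cycle $A$. The formation consists of the graph of the identity and its image under an odd cycle $U$. The signature of \cite{HR1} is cobordism invariant. For the form it is $\pm\sgn A$. For the formation it is, up to sign, the class of the unitary whose graph is the second Lagrangian. Deforming $U$ to $U_+\oplus U_-$ shows that this is $\pm\sgn U$.
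\end{proof}

\subsection{The Clifford algebra of $\ell^2(\Gamma)$}

Let $\mathcal C$ be the graded $C^*$-algebra generated by anticommuting odd self-adjoint unitaries $\gamma_x$, $x\in\Gamma$, with the action $g(\gamma_x)=\gamma_{gx}$. We use the spectral picture of graded $K$-theory \cite{HG}. Thus $K_0(B)$ consists of homotopy classes of graded $*$-homomorphisms $\mathbb S\to B\hat\otimes\mathcal K$, where $\mathbb S=C_0(\R)$ is graded by parity of functions. By the Cayley transform, a unitary matrix $W$ over $B$ with $\alpha(W)=W^*$ defines a class. The class of an even projection $p$ is given by $W=1-2p$.

\begin{prop}
\label{cliffcrit}
Let $N$ be a separable unital $\Gamma$-$C^*$-algebra and $p\in M_k(N\rtimes\Gamma)$ a projection. If $[p]=0$ in $K_0((\mathcal C\otimes N)\rtimes\Gamma)$, then $[p]$ lies in the image of $\mu_N$.
\end{prop}

\begin{proof}
Let $\mathcal A=\varinjlim \mathbb S\hat\otimes C_0(E,\operatorname{Cliff}E)$ be the algebra of \cite{HKT,HK}, where $E$ runs over the finite dimensional subspaces of $\R\Gamma\subseteq\ell^2_\R(\Gamma)$. We need two facts from those papers; see also \cite{HG}.
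\begin{itemize}
\item The Bott map $\beta:\mathbb S\to\mathcal A$ is equivariant, and its class in $E_\Gamma(\C,\mathcal A)$ has a left inverse. It is the functional calculus of $X+\sum_xw_x\gamma_x$, where $X$ and $w_x$ are the coordinates on $\R$ and $E$.
\item $\mathcal A$ is equivariantly a $C_0(Z)$-algebra for $Z=\{(w,t)\in\ell^2_\R(\Gamma)\times[0,\infty):\|w\|^2\le t\}$, with the weak topology in $w$.
\end{itemize}
Let $\mathcal A_0$ be the ideal over $\{w\ne0\}$. The $\gamma_x$ are multipliers of $\mathcal A$. The commutator $[\gamma_x,\beta(f)]$ vanishes where $w_x=0$, so it lies in $\mathcal A_0$. Hence $f\hat\otimes c\mapsto\beta(f)c$ defines an equivariant $*$-homomorphism $\mathbb S\hat\otimes\mathcal C\to\mathcal A/\mathcal A_0$. The image of $\beta$ in $E_\Gamma(\C,\mathcal A/\mathcal A_0)$ therefore factors through the inclusion $\C\to\mathcal C$. By the hypothesis and exactness, $\beta_*[p]$ comes from $K_0((\mathcal A_0\otimes N)\rtimes\Gamma)$.

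For $\delta>0$, let $O_m\subseteq Z$ be the invariant open set on which $t<1/\delta$ and at least $m$ coordinates satisfy $|w_x|>\delta$. It is empty for large $m$. On $O_m\setminus O_{m+1}$ the set of these coordinates is locally constant. For $m\ge1$ this gives a continuous equivariant map to the proper $\Gamma$-set of $m$-element subsets of $\Gamma$. So the ideal $\mathcal A_\delta$ over $O_1$ has a finite composition series with proper quotients, and $\mu_{\mathcal A_\delta\otimes N}$ is bijective by the five lemma. The ideals $\mathcal A_\delta$ exhaust $\mathcal A_0$ as $\delta\to0$. Thus $\beta_*[p]$ lies in the image of $\mu_{\mathcal A\otimes N}$. Now apply the left inverse of $\beta$ and naturality of assembly.
\end{proof}

\subsection{Index theory for indefinite forms}

Let $B$ be a unital graded $C^*$-algebra and $\mathcal E$ a graded right $B$-module with an even, nondegenerate, possibly indefinite $B$-valued Hermitian form. Let $\mathfrak B$ be a unital graded $*$-algebra of adjointable operators on $\mathcal E$ containing all operators $v\la w,\cdot\ra$. Suppose that $\mathfrak B$ has a submultiplicative seminorm for which the involution, the grading and all maps $X\mapsto\la v,Xw\ra$ are continuous. Write $\overline{\mathfrak B}$ for the completion, and $\mathfrak K$ for the closed span of the operators $v\la w,\cdot\ra$.

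We call an odd self-adjoint $F\in\overline{\mathfrak B}$ \emph{Fredholm} if $1-F^2$ has spectral radius less than $1$ in $\overline{\mathfrak B}/\mathfrak K$. We call it \emph{gapped} if the same holds in $\overline{\mathfrak B}$.

\begin{lemma}
\label{indexlemma}
Let $v_1\in\mathcal E$ be even with $A=\la v_1,v_1\ra$ invertible, and put $Q=v_1A^{-1}\la v_1,\cdot\ra$. Let $(F_s)_{s\in[0,1]}$ be a continuous path of Fredholm elements with $F_0^2=1-Q$, $F_0Q=0$ and $F_1$ gapped. Then $[\chi_+(A)]=0$ in $K_0(B)$.
\end{lemma}

\begin{proof}
Lift the path $F_s(F_s^2)^{-1/2}$ in $\overline{\mathfrak B}/\mathfrak K$ to a path of odd self-adjoint elements $F_s'$ with endpoints $F_0$ and $F_1(F_1^2)^{-1/2}$. Then $U_s=-\exp(i\pi F_s')$ lies in $1+\mathfrak K$ and satisfies $\alpha(U_s)=U_s^*=U_s^{-1}$. It runs from $1-2Q$ to $1$.

Approximate $U_s$ uniformly by $U_s'=1+Lc_sL^*$. Here $L:B^m\to\mathcal E$ is given by homogeneous vectors $v_1,\dots,v_m$, we grade $B^m$ so that $L$ is even, and $c_s\in M_m(B)$ is piecewise linear. We can arrange that $\alpha(c_s)=c_s^*$, $c_0=-2A^{-1}e_{11}$ and $c_1=0$. Let $G=L^*L$ and let $E$ be the column with blocks $(1+G)/2$ and $(1-G)/2$, so that $E^*JE=G$. Put
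$$W_s=1+Ec_sE^*J\in M_{2m}(B),\qquad W^\sharp=JW^*J.$$
Then $\alpha(W_s)=W_s^\sharp$. The maps $c\mapsto LcL^*$ and $c\mapsto EcE^*J$ preserve involutions and are multiplicative for the product $cGc'$.

Let $z\neq0$. If $z-LcL^*$ has an inverse $X\in\overline{\mathfrak B}$, then $z^{-1}(1+cL^*XL)$ inverts $z-cG$, where $L^*XL$ is defined by continuity. Hence $z-EcE^*J$ is invertible too. So for a good enough approximation the spectra of $W_s^\sharp W_s$ and $W_sW_s^\sharp$ lie in $\{|z-1|<1\}$. Replace $W_s$ by $W_s(W_s^\sharp W_s)^{-1/2}$. The endpoints are unchanged, and now $\alpha(W_s)=W_s^\sharp=W_s^{-1}$. By uniqueness of the polar decomposition, the unitaries $(W_s)_+$ satisfy $\alpha((W_s)_+)=(W_s)_+^*$. Thus $(W_0)_+$ represents zero in $K_0(B)$.

It remains to identify this class. The matrix $W_0$ is an even involution, and the first column of $E$ maps $(B,A)$ isometrically onto its $(-1)$-eigenspace with the form $J$. The even $J$-unitary $|W_0|^{1/2}$ conjugates $W_0$ to $(W_0)_+\oplus(W_0)_-$. Hence $(W_0)_\pm=1-2p_\pm$ for even projections $p_\pm$, and $(B,A)$ is evenly isometric to $(p_+B^m,1)\oplus(p_-B^m,-1)$. For two decompositions of a form into a positive and a negative part, projection identifies the positive parts. Therefore $[p_+]=[\chi_+(A)]$.
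\end{proof}

\section{The de Rham complex of the space of histories}
\label{sechist}

The constructions of this section depend on a small number $\eps>0$. We set
$$r=\eps^{-16},\qquad R=\eps^{-12},\qquad\tau=\eps^{26}.$$
Constants $C$ and the notation $O(\cdot)$ are independent of $\eps$, except in Subsection \ref{subfinite}. They may depend on finitely many given group elements.

\subsection{Gibbs measures}

Fix $\kappa$ with $\sum_x\exp(-\kappa|x|/4)<\infty$. For real $z\in\ell^1(\Gamma)$ put
$$f_z(x)=\sum_{g}z(g)\big(|g^{-1}x|-|g|\big),\qquad\text{so that}\quad|f_z(x)|\le\|z\|_1|x|.$$
If $z$ has total mass $1$, then $f_z(x)/|x|\to1$ at infinity. We let $Pz$ be the probability measure proportional to $\exp(-\kappa f_z)$. The map $P$ is smooth from this affine hyperplane to $\ell^1(\Gamma)$. It is equivariant because $f_{gz}(gx)-f_z(x)$ is independent of $x$. For a bounded function $G$ on $\Gamma$, the derivative of $\la Pz,G\ra$ in the direction $v$ is
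\begin{equation}
\label{cov}
-\kappa\operatorname{Cov}_{Pz}(G,f_v),
\end{equation}
and the higher derivatives are the corresponding joint cumulants. Put $\ell(x)=\min\{|x|,R\}$.

\begin{lemma}
\label{gibbs}
Let $z$ be a probability measure on $\Gamma$.
\begin{enumerate}
\item If $z\{|x|\le L\}\ge\frac9{10}$, then $Pz(x)\le\exp(-\kappa|x|/2)$ for $|x|\ge7L$.
\item $\la Pz,\ell\ra\le C(1+\la z,\ell\ra)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $f_z(x)\ge\frac45|x|-2L$, and the normalizing constant is at least $1$ since $f_z(e)=0$. For (2) put $L=10\la z,\ell\ra$. If $L\ge R$ the claim is trivial. Otherwise (1) applies, by Markov's inequality.
\end{proof}

\subsection{Histories and norms on forms}

A \emph{history} is a step function $y:[0,2)\to\Gamma$. We think of $y(a)$ as the position occupied $a$ units of time ago. Let $Y$ be the set of histories and $y_e$ the constant history at $e$.

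Let $I\subseteq\R\Gamma$ be the augmentation ideal. We embed $Y$ in the affine space $\mathcal Y=y_e+\mathcal D\otimes I$, where $\mathcal D$ consists of the distributions on $(-\infty,2)$ supported in $[0,2)$. Smoothness on $\mathcal Y$ is tested along smooth curves, and the usual Cartan calculus applies \cite{KM}. The group acts on the values of histories, and $\pi(g)=(g^{-1})^*$ is the action on forms. The semiflow
$$\Phi_ty=y_e+(y-y_e)(\cdot-t),\qquad t\ge0,$$
adds a stay of length $t$ at $e$. It preserves $Y$ and is constant for $t\ge2$. Its vector field is $V(y)=\delta_0e-y'$, where $\delta_a$ is the Dirac distribution at $a$.

Fix a smooth probability density $\theta$ supported in $[\frac18,\frac14]$. We observe a history on two time scales. Put $r_0=1$, $r_1=r$ and $\theta_i(a)=r_i\theta(r_ia)$. For $a\le1$ define
$$z_i(y,a)=\int\theta_i(a'-a)\,y(a')\,da'.$$
For $a\in[0,1]$ this has total mass $1$, and we set $p_i(y,a)=Pz_i(y,a)$. Let
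$$w_0=\theta,\qquad w_1(a)=\exp\Big(-\frac1{1-a}\Big)\int_{-\infty}^a\theta_1\quad(a<1),$$
with $w_1(a)=0$ for $a\ge1$. Both functions are smooth and supported in $[0,1]$, and
\begin{equation}
\label{window}
\|w_i\|_\infty+\|w_i'\|_1\le C,\qquad w_1'\le\theta_1-w_1.
\end{equation}
We obtain smooth equivariant maps
$$q_i:\mathcal Y\to\ell^1(\Gamma),\qquad q_i(y)=\int w_i(a)\,p_i(y,a)\,da.$$

Forms will be evaluated on $V$ and on the space $\mathcal J$ spanned by the vectors $\delta_av$ with $0\le a<2$ and $v\in I$. Let $\mathcal V=\R\mathbf v\oplus\mathcal J$, where the formal generator $\mathbf v$ is interpreted at the point $y$ as $V(y)$. A pair $m=(m_0,m_1)$ of Borel families of probability measures on $\Gamma$, indexed by $[-1,1]$, is \emph{admissible at} $y\in Y$ if $m_i(a)=p_i(y,a)$ for $a\ge0$. The values for $a<0$ are arbitrary; they allow for every possible future of $y$. Such a pair defines a Hilbert seminorm on $\mathcal V$:
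$$|c\mathbf v+v|_m^2=c^2+\sum_{i=0,1}\frac1{r_i}\int_{-1}^1\Var_{m_i(a)}\big(f_{z_i(v,a)}\big)\,da.$$
It extends to a Hilbert seminorm on the complexified exterior algebra $\bigwedge^*\mathcal V$. Since $r_i^{-1}\|\theta_i\|_2^2=\|\theta\|_2^2$, we have
\begin{equation}
\label{jump}
|\delta_a(g-e)|_m\le C|g|.
\end{equation}
For a complex valued form $\omega$ on $\mathcal Y$ and $y\in Y$ put
$$|\omega|_y=\sup\big\{|\omega_y(\xi)|:\ |\xi|_m\le1\text{ for all $m$ admissible at }y\big\},\qquad\|\omega\|_0=\sup_{y\in Y}|\omega|_y.$$
Let $\Omega$ be the space of forms with $\|\omega\|_0+\|d\omega\|_0<\infty$. A covector $\vartheta$ at $y$ is \emph{$L$-dominated} if $|\vartheta(v)|\le L|v|_m$ for all $v\in\mathcal V$ and every admissible $m$.

\begin{lemma}
\label{pointwise}
The following hold at each $y\in Y$, in all degrees.
\begin{enumerate}
\item $|\iota_V\omega|_y\le|\omega|_y$, and $|\vartheta\wedge\omega|_y\le L|\omega|_y$ if $\vartheta$ is $L$-dominated.
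\item $|\Phi_t^*\omega|_y\le|\omega|_{\Phi_ty}$ and $|g^*\omega|_y\le(1+C|g|)\,|\omega|_{gy}$.
\item For bounded $G:\Gamma\to\R$, the covector $d\la q_i,G\ra$ is $C\sqrt{r_i}\,\|G\|_\infty$-dominated.
\end{enumerate}
\end{lemma}

\begin{proof}
On the exterior algebra of a Hilbert space, exterior and interior multiplication are bounded by the norm of the vector. Applying this to each $|\cdot|_m$ gives (1).

The differential of $\Phi_t$ fixes $\mathbf v$ and shifts $\mathcal J$. Let $m$ be admissible at $\Phi_ty$. Since $p_i(\Phi_ty,a+t)=p_i(y,a)$ for $0\le a\le1-t$, the families $a\mapsto m_i(a+t)$ extend to a pair $m'$ admissible at $y$. Then $|d\Phi_t(v)|_m\le|v|_{m'}$, and a contraction induces a contraction on exterior algebras. The action of $g$ on $\mathcal J$ is isometric from $|\cdot|_m$ to $|\cdot|_{gm}$, and $dg(\mathbf v)=\mathbf v+\delta_0(g-e)$. On $\bigwedge^*\mathcal V$ this shear is the identity plus the product of one interior and one exterior multiplication. Now (2) follows from \eqref{jump}.

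For $v\in\mathcal J$, formula \eqref{cov} and the Cauchy--Schwarz inequality give
$$|d\la q_i,G\ra(v)|\le\kappa\|G\|_\infty\int w_i(a)\Var_{p_i(y,a)}\big(f_{z_i(v,a)}\big)^{1/2}da\le C\sqrt{r_i}\,\|G\|_\infty|v|_m.$$
For $a\ge0$ we have $Vz_i=-\partial_az_i$. Hence $Vq_i=\int w_i'(a)p_i(y,a)\,da$, which is bounded in $\ell^1(\Gamma)$ by \eqref{window}. This proves (3).
\end{proof}

\subsection{The Witten deformation}

Our potential is $\varphi=r\la q_1,\ell\ra$. We enlarge it to a function which decreases along the semiflow. For a probability measure $z$ put
$$n(z)=\la Pz,\ell\ra+\sum_{x,x'}z(x)\,Pz(x')\,\ell(x^{-1}x').$$
The second term is $\Gamma$-invariant. The triangle inequality for $\ell$ and Lemma \ref{gibbs}(2) give
\begin{equation}
\label{nbound}
\la z,\ell\ra\le n(z)\le C(1+\la z,\ell\ra).
\end{equation}
On $Y$ define
$$\psi_1(y)=r\int w_1(a)\,n(z_1(y,a))\,da,\qquad\psi_2(y)=\int_0^2re^{-ra}\ell(y(a))\,da.$$

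\begin{lemma}
\label{lyap}
There is a constant $K$, independent of $\eps$, such that $\psi=\psi_1+K\psi_2$ has the following properties on $Y$.
\begin{enumerate}
\item $|(\psi-\varphi)(gy)-(\psi-\varphi)(y)|\le K|g|$.
\item $\psi(\Phi_ty)\le e^{-t}\psi(y)+Crt$.
\item $\la q_0(y),\ell\ra\le C(1+\psi(y)/r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\psi_1-\varphi$ is invariant and $|\ell(gx)-\ell(x)|\le|g|$.

Since $\ell(e)=0$, we have $\psi_2(\Phi_ty)\le e^{-rt}\psi_2(y)$. For $a$ in the support of $\theta_1$ we have $\la z_1(y,a),\ell\ra\le C\psi_2(y)$. So \eqref{window} and \eqref{nbound} show that along the semiflow
$$\dot\psi_1=r\int w_1'(a)\,n(z_1(y,a))\,da\le-\psi_1+C_1r(1+\psi_2).$$
With $K=2C_1$ and $r\ge2$ we get $\dot\psi\le-\psi+C_1r$ almost everywhere. This proves (2).

By Lemma \ref{gibbs}(2), $\la q_0,\ell\ra\le C(1+\int(\theta*\theta)\,\ell\circ y)$. By \eqref{nbound}, $\psi_1\ge r\int(w_1*\theta_1)\,\ell\circ y$. The bounded function $\theta*\theta$ is supported in $[\frac14,\frac12]$, where $w_1*\theta_1\ge e^{-2}$. This proves (3).
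\end{proof}

For $s\in[0,1]$ we give $\Omega$ the seminorm
$$\|\omega\|_s=\sup_{y\in Y}e^{-s(\psi-\varphi)(y)}|\omega|_y.$$
For fixed $\eps$ these seminorms are equivalent, since $\psi$ and $\varphi$ are bounded. Suppressing $s$ from the notation, put
$$D=\eps^{25}(d+s\,d\varphi),\qquad T=e^{-s\varphi}\Phi_\tau^*e^{s\varphi},\qquad h=-\eps^{-25}\int_0^\tau e^{-s\varphi}\iota_V\Phi_t^*e^{s\varphi}\,dt.$$
Cartan's formula gives
\begin{equation}
\label{cartan}
D^2=0,\qquad[D,T]=0,\qquad[D,h]=1-T.
\end{equation}
Fix a smooth $\lambda_0:\R\to[0,1]$ equal to $1$ on $(-\infty,\frac1{20}]$ and to $0$ on $[\frac1{10},\infty)$. Define the cutoff $\lambda=\lambda_0(\la q_0,\ell\ra/R)$.

\begin{prop}
\label{estimates}
Fix $g\in\Gamma$. In the operator norm for $\|\cdot\|_s$, uniformly in $s$:
\begin{enumerate}
\item $\pi(g)$ and $T$ are $O(1)$;
\item $h$, $[D,\pi(g)]$, $[D,\lambda]$ and $[\pi(g),\lambda]$ are $O(\eps)$;
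\item if $s=1$, then $(1-\lambda)T$ and $T(1-\lambda)$ are $O(\eps)$.
\end{enumerate}
\end{prop}

\begin{proof}
The bound for $\pi(g)$ follows from Lemmas \ref{pointwise}(2) and \ref{lyap}(1). At the point $y$, the weighted norm of $e^{-s\varphi}\Phi_t^*e^{s\varphi}\omega$ is at most
\begin{equation}
\label{damp}
\exp\big(s(\psi(\Phi_ty)-\psi(y))\big)\,\|\omega\|_s.
\end{equation}
For $t\le\tau$ the exponential is at most $\exp(Cr\tau)=O(1)$. So $T=O(1)$ and $h=O(\eps^{-25}\tau)=O(\eps)$.

We have $\varphi\circ g^{-1}-\varphi=r\la q_1,G\ra$ with $\|G\|_\infty\le|g|$. By Lemma \ref{pointwise}, $[D,\pi(g)]=O(\eps^{25}r^{3/2})=O(\eps)$. Similarly $d\lambda$ is $C$-dominated, and $|\lambda\circ g^{-1}-\lambda|\le C|g|/R$. This proves (2).

If $\lambda\ne1$ at $y$ or at $\Phi_\tau y$, then $\psi(y)\ge rR/C$ for small $\eps$, by parts (2) and (3) of Lemma \ref{lyap}. Hence $\psi(\Phi_\tau y)-\psi(y)\le C-rR\tau/C$. Since $rR\tau=\eps^{-2}$, part (3) follows from \eqref{damp}.
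\end{proof}

\subsection{The position vector}

Define an equivariant map from $\mathcal Y$ to the nonnegative unit vectors of $\ell^2(\Gamma)$ by
$$u=(u_x)_{x\in\Gamma}=\sqrt{P(Pq_0)}.$$
The two further applications of $P$ make its derivative nuclear.

\begin{lemma}
\label{position}
Let $y\in Y$ satisfy $\la q_0(y),\ell\ra\le R/10$. Then $u_x(y)^2\le\exp(-\kappa|x|/2)$ for $|x|\ge49R$. Moreover $du=\sum_x\vartheta_x\otimes\xi_x$ at $y$, where $\xi_x\in\ell^2_\R(\Gamma)$, the covector $\vartheta_x$ is $L_x$-dominated, and $\sum_xL_x\|\xi_x\|\le CR^2$.
\end{lemma}

\begin{proof}
Put $p=Pq_0$. Lemma \ref{gibbs}(1) applies to $q_0$ with $L=R$ and then, for small $\eps$, to $p$ with $L=7R$. This gives the first claim. It also shows that the $j$-th moments of $p$ and $Pp$ are $O(R^j)$.

The function $G_{x,x'}(g)=|g^{-1}x|-|g^{-1}x'|$ is bounded by $|x|+|x'|$, and
$$\vartheta_x:=d\big(p(x)\big)=-\kappa\,p(x)\sum_{x'}p(x')\,d\la q_0,G_{x,x'}\ra.$$
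By Lemma \ref{pointwise}(3) we may take $L_x=Cp(x)(|x|+R)$, so that $\sum_xL_x\le CR$. Write $f_x$ for the function attached to the point mass at $x$. The chain rule gives $du=\sum_x\vartheta_x\otimes\xi_x$ with $\xi_x=-\frac\kappa2u\cdot(f_x-\la Pp,f_x\ra)$. Since $|f_x(x')|\le|x'|$, we have $\|\xi_x\|\le CR$ for every $x$.
\end{proof}

\subsection{Finite memory and finite rank}
\label{subfinite}

Here $\eps$ is fixed and $\|\cdot\|=\|\cdot\|_0$. Call a function on $\mathcal Y$ \emph{basic} if it is a smooth function of $(q_0,q_1)\in\ell^1(\Gamma)^2$ whose derivatives of each order are bounded on the image of $Y$. By Lemma \ref{pointwise}, multiplication by a basic function or by its differential is bounded on $\Omega$. The functions $\varphi$, $e^{\pm s\varphi}$ and $\lambda$ are basic. So is $\lambda u_x$: since $|f_v(x)|\le\|v\|_1|x|$, the derivatives of $P$ are controlled by the moments estimated in Lemma \ref{position}.

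Let $\mathfrak F$ be the span of the operators $\omega\mapsto\zeta(\omega)\omega_0$, where $\omega_0\in\Omega$ and both $\zeta$ and $\zeta\circ d$ are bounded functionals. Let $\mathfrak O$ be the algebra of operators on $\Omega$ generated by $\mathfrak F$, the basic functions, their differentials, $\pi(\Gamma)$, $\Phi_\tau^*$ and $\int_0^\tau\iota_V\Phi_t^*\,dt$. Its elements are bounded, and it is closed under $[d,\cdot]$ and complex conjugation. The same is true of the ideal $\mathfrak T\subseteq\mathfrak O$ generated by $\mathfrak F$ and $\Phi_\tau^*$. For every $s$ we have $h\in\mathfrak O$ and $T\in\mathfrak T$.

\begin{lemma}
\label{finiterank}
If $k\tau\ge2$, then $\mathfrak T^k$ lies in the closure of $\mathfrak F$ for the seminorm $\|X\|+\|[d,X]\|$.
\end{lemma}

\begin{proof}
We begin with a regularity statement. Let $\Psi_t$, $t\in[0,\tau]^j$, be a composite of group elements and of $\Phi_{t_1},\dots,\Phi_{t_j}$. Let $f'$ be a partial derivative in $t$, of any order, of $f\circ\Psi_t$ with $f$ basic. We claim that $f'$ is bounded, and that at each $y\in Y$ we have $|df'(v)|\le C|v|_m$ for some admissible $m$, uniformly in $t$ and $y$.

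By the chain rule it suffices to treat $f=\la q_i,G\ra$, uniformly for $\|G\|_\infty\le1$. With $|t|=t_1+\dots+t_j$ we have
$$f(\Psi_ty)=\int w_i(a+|t|)\,\big\la P\big(gz_i(y,a)+z'(a,t)\big),G\big\ra\,da.$$
Here $g$ is fixed, and $z'$ is the contribution of the new part of the history. It is smooth, independent of $y$, and supported on a fixed finite subset of $\Gamma$. Derivatives in $t$ therefore fall on $w_i$, or on $P$ in directions $v$ for which $f_v$ is uniformly bounded. The resulting cumulants are bounded. After one more derivative in a direction $v\in\mathcal J$, they are bounded by a constant times the standard deviation of $f_{z_i(v,a)}$ with respect to $g^{-1}p_i(\Psi_ty,a+|t|)$. These measures extend to a pair $m$ admissible at $y$. Finally, $df'(\mathbf v)$ is a derivative in one more time variable. This proves the claim.

Variance is concave in the measure, so the average of finitely many admissible pairs dominates each of them up to a constant. Hence every product $f_0'\,df_1'\wedge\dots\wedge df_l'$ of such functions is bounded in norm, uniformly in $t$. The same holds for all its $t$-derivatives, so it depends smoothly on $t$ in norm.

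Now let $X$ be a word in the generators of $\mathfrak O$ with at least $k$ factors $\Phi_\tau^*$. Since $\mathfrak F$ is an ideal, we may assume that no factor lies in $\mathfrak F$. If $X$ has $j$ integral factors, it is given by integration along the fibre:
$$X\omega=\int_{[0,\tau]^j}\Xi\wedge\Psi^*\omega,\qquad\Xi=\sum_Sdt_S\wedge\Xi_S(t).$$
The map $\Psi:[0,\tau]^j\times\mathcal Y\to\mathcal Y$ is independent of $y$, because the total flow time is at least $2$. So $\Psi^*\omega$ is a form on the cube, with coefficients bounded by $C\|\omega\|$. The forms $\Xi_S(t)$ and $d\Xi_S(t)$ are sums of products as above. By Stokes' theorem, $\|X\|+\|[d,X]\|$ is bounded by a constant times the $C^1$-norms of $t\mapsto\Xi_S(t)$ and $t\mapsto d\Xi_S(t)$. Replacing the $\Xi_S$ by their Bernstein polynomials therefore approximates $X$. The approximants lie in $\mathfrak F$, again by Stokes' theorem.
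\end{proof}

\section{Signatures and the image of the assembly map}
\label{secsgn}

\begin{theorem}
\label{mainsgn}
Let $N$ be a separable unital $\Gamma$-$C^*$-algebra. If $A$ is an even cycle over $N[\Gamma]$, then $[\chi_+(A)]$ lies in the image of $\mu_N$. If $U$ is an odd cycle over $N[\Gamma]$, then $\sgn U$ lies in the image of $\mu_N$.
\end{theorem}

The even case takes up the next three subsections. We fix $A=\sum_gA_gg\in GL_k(N[\Gamma])$ and put $B=M_k((\mathcal C\otimes N)\rtimes\Gamma)$. Constants may now depend on $A$.

\subsection{The Hermitian square}

For $S\in\mathfrak F$, let $\bar S$ be its complex conjugate. Let $\Theta S$ be obtained from $S$ by changing the sign of the block that maps odd forms to odd forms. The module $\mathcal E=\mathfrak F\otimes B$, with its total grading, carries the even Hermitian form
$$\la S\otimes b,S'\otimes b'\ra=\operatorname{tr}(\bar S\,\Theta S')\,b^*b'.$$
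Let $\nu$ be the parity operator on forms. For homogeneous $X\in\mathfrak O+\mathfrak Od$ and $b\in B$ define
\begin{gather*}
X^L(S\otimes b')=XS\otimes b',\qquad X^R(S\otimes b')=\nu^{|X|}SX\otimes b',\\
b\,(S\otimes b')=(-1)^{|b||S|}S\otimes bb'.
\end{gather*}
These three families commute with one another in the graded sense, and $(XX')^R=X'^RX^R$. Writing $\sharp$ for the adjoint, cyclicity of the trace gives $(X^L)^\sharp=\bar X^R$ and $b^\sharp=b^*$.

Give $\Omega\otimes B^*$ the seminorm $\sup_{\|b\|\le1}\|\la\omega,b\ra\|_s$. An element $\sum S_j\otimes b_j$ of $\mathcal E$ maps $\Omega\otimes B^*$ to $\Omega$ by $\omega\mapsto\sum S_j\la\omega,b_j\ra$, and we give $\mathcal E$ the operator seminorm. Each functional $\la v,\cdot\ra$ is bounded. From now on we divide $\mathcal E$ by the null space of its form, and use the quotient seminorm.

Let $\mathfrak A$ be the span of the operators $bX^LX'^R$ with $X,X'\in\mathfrak O$. We measure an element of $\mathfrak A$ by the larger of the operator norms of it and its adjoint. For homogeneous $X$ and $b$, the operators $X^L$, $X^R$ and $b$ are bounded by the norms of $X$ and $b$. The following pointwise bounds also hold.
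\begin{itemize}
\item Left or right multiplication by a homogeneous $B$-valued function is bounded by its supremum on $Y$. An operator $\sum f_j^Lf_j'^R$ is bounded by the supremum of $|\sum f_j(y)f_j'(y')|$.
\item Left or right multiplication by a homogeneous $B$-valued $1$-form is bounded by $L$, if at each point it equals $\sum\vartheta_j\otimes b_j$ with $\vartheta_j$ being $L_j$-dominated and $\sum L_j\|b_j\|\le L$.
\end{itemize}
Indeed, right multiplication is composition with a pointwise operator on $\Omega\otimes B^*$. For left multiplication, fix the point $y$ at which the output is evaluated. The coefficients are then constants and can be moved to the input. Lemma \ref{pointwise}(1) takes care of the covectors.

We now define
\begin{gather*}
\hat D=D^L+D^R,\qquad\hat T=T^LT^R,\qquad\hat h=\tfrac12\big(h^L(1+T^R)+(1+T^L)h^R\big),\\
\hat\lambda=\lambda^L\lambda^R,\qquad\hat c=\tfrac12\sum_{|x|\le50R}\gamma_x\big((\lambda u_x)^L\lambda^R+\lambda^L(\lambda u_x)^R\big).
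\end{gather*}
All five operators are $\sharp$-self-adjoint. The derivation $\partial=[\hat D,\cdot]$ preserves $\mathfrak A$. By \eqref{cartan},
$$\hat D^2=0,\qquad\partial\hat T=0,\qquad\partial\hat h=1-\hat T.$$
The rule $A\mapsto\hat A=\sum_gA_gg\,\pi(g)^L\pi(g^{-1})^R$ defines a unital $*$-homomorphism $M_k(N[\Gamma])\to\mathfrak A$.

\begin{lemma}
\label{hatest}
Uniformly in $s$, the operators $\hat A^{\pm1}$, $\hat T$, $\hat\lambda$, $\hat c$ are $O(1)$, and
$$\hat h,\quad\partial(\hat A^{\pm1}),\quad\partial\hat\lambda,\quad\partial\hat c,\quad[\hat A,\hat\lambda],\quad[\hat A,\hat c]$$
are $O(\eps)$. For $s=1$, so are $(1-\hat\lambda)\hat T$ and $\hat T(1-\hat\lambda)$. Moreover,
\begin{equation}
\label{twothirds}
\|1-(1-s\hat\lambda)^2-s^2\hat c^2\|\le\tfrac23+O(\eps).
\end{equation}
\end{lemma}

\begin{proof}
Both $A$ and $A^{-1}$ are finite sums, and $1-\hat\lambda=(1-\lambda)^L+\lambda^L(1-\lambda)^R$. So the statements not involving $\hat c$ follow from Proposition \ref{estimates}.

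For real $\xi$ we have $\|\sum\xi_x\gamma_x\|=\|\xi\|_2$. Hence $\|\hat c\|\le1$, and Lemma \ref{position} gives $\partial\hat c=O(\eps^{25}R^2)=O(\eps)$. The coefficients $A_g$ commute with $\hat c$. Since $u$ is equivariant, conjugation by $g\,\pi(g)^L\pi(g^{-1})^R$ only translates the cutoff $\lambda$ and the ball $\{|x|\le50R\}$. Both changes are $O(\eps)$, the second by the tail bound in Lemma \ref{position}.

Let $u'$ be the restriction of $u$ to this ball. Then $\hat c^2$ is multiplication by the function $\frac14\hat\lambda^2\|u'(y)+u'(y')\|^2$. Since $u'\ge0$, this function lies between $(\frac12-O(\eps))\hat\lambda^2$ and $\hat\lambda^2$. Now \eqref{twothirds} follows from $\frac13\le(1-t)^2+\frac12t^2$ and $(1-t)^2+t^2\le1$ on $[0,1]$.
\end{proof}

\subsection{An intermezzo on spectral radii}

The operator $\hat D$ is unbounded, and we adjoin it as follows. Let $\mathfrak B=\mathfrak A+\mathfrak A\hat D$. To a presentation $X=X_0+X_1\hat D$ we attach the matrix
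$$\Mat(X)=\begin{pmatrix}X_0&X_1\\ \partial X_0&\alpha(X_0)+\partial X_1\end{pmatrix},$$
whose rows present $X$ and $\hat DX$. Presentations multiply by the rules $\hat DX_0=\partial X_0+\alpha(X_0)\hat D$ and $\hat D^2=0$, and $\Mat$ is multiplicative. Norm matrices by their largest row sum, and give $X$ the infimum of $\|\Mat(X)\|$ over all presentations. This is a submultiplicative seminorm on $\mathfrak B$, for which $\sharp$, $\alpha$ and all matrix coefficients are continuous. Changing $s$ changes $\hat D$ by an element of $\mathfrak A$, so neither $\mathfrak B$ nor its topology depends on $s$.

Let $\mathfrak I\subseteq\mathfrak A$ be the span of the operators $bX^LX'^R$ with $X,X'\in\mathfrak T$. It is a graded $*$-ideal, it is preserved by $\partial$, and it contains $\hat T$. The operators with $X,X'\in\mathfrak F$ have the same span as the operators $v\la w,\cdot\ra$. As before, $\mathfrak K$ is the closure of this span in $\overline{\mathfrak B}$.

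\begin{lemma}
\label{radius}
Suppose that $\Mat(X)$ is congruent modulo $\mathfrak I$ to a matrix $\Mat'$ with $\|\Mat'\|\le\frac34$. Then $X$ has spectral radius at most $\frac34$ in $\overline{\mathfrak B}/\mathfrak K$.
\end{lemma}

\begin{proof}
Let $\mathfrak J$ be the closure of the ideal $\mathfrak I+\mathfrak I\hat D$. Modulo $\mathfrak J$, the power $X^n$ is presented by the first row of $\Mat'^n$. The Leibniz rule gives $\|\partial(\Mat'^n)\|\le n\|\partial\Mat'\|(\frac34)^{n-1}$. So the spectral radius of $X$ modulo $\mathfrak J$ is at most $\frac34$. By Lemma \ref{finiterank}, the ideal $\mathfrak J/\mathfrak K$ is nilpotent, and dividing by a nilpotent ideal does not change spectra.
\end{proof}

\subsection{Proof of Theorem \ref{mainsgn} for even cycles}

We apply Lemma \ref{indexlemma} to the form $\la\cdot,\hat A\,\cdot\ra$ on $\mathcal E$, whose adjoint operation is $X^\dagger=\hat A^{-1}X^\sharp\hat A$. Put
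$$E_s=(1-s\hat\lambda)(\hat D+\hat h)+s\hat c,\qquad F_s=\tfrac12(E_s+E_s^\dagger),$$
where $\hat D$ and $\hat h$ are taken at the parameter $s$. The $F_s$ form a continuous path of odd $\dagger$-self-adjoint elements of $\mathfrak B$.

Write $\approx$ for equality of matrices up to entries in $\mathfrak I$ and entries that are $O(\eps)$. By Lemma \ref{hatest},
$$\Mat(\hat D)=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad\Mat(\hat h)=\begin{pmatrix}\hat h&0\\1-\hat T&-\hat h\end{pmatrix}\approx\begin{pmatrix}0&0\\1&0\end{pmatrix},$$
and $\Mat(X)=\operatorname{diag}(X,\alpha(X))+O(\eps)$ for $X=\hat A^{\pm1},\hat\lambda,\hat c$. Since $\hat A$ commutes with $\hat\lambda$ and $\hat c$ up to $O(\eps)$, we obtain
\begin{equation}
\label{model}
\Mat(F_s)\approx\begin{pmatrix}s\hat c&1-s\hat\lambda\\1-s\hat\lambda&-s\hat c\end{pmatrix}.
\end{equation}
The square of the right hand side is $(1-s\hat\lambda)^2+s^2\hat c^2$ times the identity. By \eqref{twothirds} and Lemma \ref{radius}, every $F_s$ is Fredholm once $\eps$ is small.

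For $s=1$, the only terms from $\mathfrak I$ discarded in \eqref{model} are $O(1)$ multiples of $(1-\hat\lambda)\hat T$ and $\hat T(1-\hat\lambda)$. These are $O(\eps)$. Hence $\|\Mat(1-F_1^2)\|\le\frac23+O(\eps)$, and $F_1$ is gapped.

Now let $s=0$. Then $\hat D$ commutes with $\hat A$, so $\hat D^\dagger=\hat D$. Choose $j$ with $j\tau\ge2$. The operator $\Pi=T^j\in\mathfrak F$ evaluates the degree zero part of a form at $y_e$. Put $v_1=\Pi\otimes1$. Since $\operatorname{tr}(\Pi\,\pi(g)\Pi\pi(g)^{-1})=1$ for all $g$, we have
$$\la v_1,\hat Av_1\ra=A,\qquad\hat Dv_1=0,\qquad\hat T^j=v_1\la v_1,\cdot\ra.$$
The $\dagger$-self-adjoint idempotent $Q=v_1A^{-1}\la v_1,\hat A\,\cdot\ra$ therefore satisfies $\hat DQ=Q\hat D=0$ and $(1-Q)\hat T^j=0$. Let $H$ be the $\dagger$-self-adjoint part of
$$(1-Q)\,\hat h\,(1+\hat T+\dots+\hat T^{j-1})(1-Q).$$
Then $\partial H=1-Q$ and $HQ=QH=0$. It follows that $\hat DH\hat D=\hat D$ and that $H^2$ commutes with $\hat D$. So the odd $\dagger$-self-adjoint element $F=\hat D+H\hat DH$ satisfies
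$$F^2=1-Q,\qquad FQ=0.$$
Modulo $\mathfrak I$ we have $H\equiv\frac12(\hat h+\hat h^\dagger)$, so $\Mat(H)\approx\Mat(\hat h)$. Consequently
$$\Mat(F)\approx\begin{pmatrix}0&1\\1&0\end{pmatrix}\approx\Mat(F_0).$$
By Lemma \ref{radius}, the segment from $F$ to $F_0$ consists of Fredholm elements for small $\eps$.

Fix such an $\eps$. We have joined $F$ to the gapped element $F_1$ through Fredholm elements. Lemma \ref{indexlemma} gives $[\chi_+(A)]=0$ in $K_0(B)$, and Proposition \ref{cliffcrit} completes the proof.\qed

\subsection{Proof of Theorem \ref{mainsgn} for odd cycles}

Let $W_t$ be Whitehead's rotation path from $1$ to $U\oplus U^{-1}$. This path and its inverse are matrices over $C[0,1]\otimes_{\mathrm{alg}}N[\Gamma]$. The loop $A_t=W_t^*(J\oplus-J)W_t$ is an even cycle over $(C(S^1)\otimes N)[\Gamma]$. The clutching function of its positive bundle is homotopic to the compression of $W_1^{-1}$ to the positive subspace of $J\oplus-J$. Deforming $U$ to $U_+\oplus U_-$ shows that this compression has class $-[U_+]+[U_-]$. Thus the $K_1$-component of $[\chi_+(A)]$ in
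$$K_0(C(S^1)\otimes(N\rtimes\Gamma))\cong K_0(N\rtimes\Gamma)\oplus K_1(N\rtimes\Gamma)$$
is $\pm\sgn U$. Assembly respects this splitting, so the claim follows from the even case.\qed

\section{Proof that $\rho(f)$ vanishes}
\label{secrho}

\begin{theorem}
\label{mainrho}
Let $\tilde M\to M$ be a $\Gamma$-covering of a closed manifold. The signature of every cycle over $D[\tilde M]$ maps to zero in $\mathcal S_*(\Gamma)$. In particular, $\rho(f)$ maps to zero in $\mathcal S_{n+1}(\Gamma)$ for every orientation preserving homotopy equivalence $f:M'\to M$ of closed oriented smooth $n$-manifolds.
\end{theorem}

We factor the map to $\mathcal S_*(\Gamma)$ through a crossed product whose assembly map has trivial domain. As a model for $\EG$ take the full simplex $\Delta$ on $\Gamma$, which is the union of the Rips complexes $Z_d$. Choose an equivariant map $\tilde M\to\Delta$, and use it to regard the $\tilde M$-module $\mathcal H_M$ as a module over $\Delta$. Put
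$$\mathcal H=\mathcal H_M\oplus\big(\ell^2(\Delta_\Q)\otimes\ell^2(\Gamma)\otimes\ell^2(\mathbb N)\big),$$
where $\Delta_\Q$ is the set of points with rational coordinates. For a subcomplex $Z$, let $\mathcal H_Z$ be the part of $\mathcal H$ supported on $Z$. For a finite set $\sigma\subseteq\Gamma$, spanning the simplex $\Delta_\sigma$, let $N_\sigma$ be the $C^*$-algebra of operators on $\mathcal H_{\Delta_\sigma}$ that commute with $C(\Delta_\sigma)$ modulo compact operators. These algebras increase with $\sigma$. The closure $N$ of their union is a $\Gamma$-$C^*$-algebra under conjugation.

\begin{lemma}
\label{acyclic}
$K_*(N\rtimes\Gamma_0)=0$ for every finite subgroup $\Gamma_0\subseteq\Gamma$.
\end{lemma}

\begin{proof}
The $\Gamma_0$-invariant sets $\sigma$ are cofinal. For such a set, $N_\sigma\rtimes\Gamma_0$ is the algebra $D^*(\Delta_\sigma)^{\Gamma_0}$ formed on $\mathcal H_{\Delta_\sigma}\otimes\ell^2(\Gamma_0)$. The simplex is equivariantly contractible, so $K_*^{\Gamma_0}(\Delta_\sigma)\to K_*(C^*(\Gamma_0))$ is bijective. The analytic surgery exact sequence for $\Gamma_0$ gives $K_*(N_\sigma\rtimes\Gamma_0)=0$. Now pass to the limit.
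\end{proof}

\begin{lemma}
\label{factor}
There is a $*$-homomorphism $j:D[\tilde M]\to N[\Gamma]$ such that the map $K_*(D^*(\tilde M)^\Gamma)\to\mathcal S_*(\Gamma)$ factors through $j_*:K_*(D^*(\tilde M)^\Gamma)\to K_*(N\rtimes\Gamma)$.
\end{lemma}

\begin{proof}
Choose a real function $\varrho\in C_c(\tilde M)$ with $\sum_gg(\varrho)^2=1$ and put
$$j(X)=\sum_g\big(\varrho\,X\,g(\varrho)\big)\,g.$$
The sum is finite because $X$ has finite propagation, and its coefficients lie in $\bigcup N_\sigma$. Invariance of $X$ and the condition on $\varrho$ show that $j$ is a $*$-homomorphism. In the other direction, the formula
$$j'(Xg)=\sum_{x\in\Gamma}x(X)\otimes e_{x,xg},\qquad X\in\textstyle\bigcup N_\sigma,$$
defines a $*$-homomorphism into $\varinjlim_dD^*(Z_d)^\Gamma$, formed on the modules $\mathcal H_{Z_d}\otimes\ell^2(\Gamma)$. It extends to $N\rtimes\Gamma$, since each $N_\sigma$ is a $C^*$-algebra. We have $j'j(X)=WXW^*$, where $W\xi=\sum_xx(\varrho)\xi\otimes\delta_x$. This is an equivariant isometry covering $\tilde M\to Z_d$ for large $d$. So $j'j$ induces the canonical map to $\mathcal S_*(\Gamma)$.
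\end{proof}

\begin{proof}[Proof of Theorem \ref{mainrho}]
Let $A$ be an even cycle over $D[\tilde M]$. Then $A'=j(A)-(1-j(1))$ is an even cycle over the algebraic crossed product of the unitalization $N^+$, and $\chi_+(A')=j(\chi_+(A))$. By Lemma \ref{acyclic} and countable exhaustion, there is a separable invariant subalgebra $N_0\subseteq N$ such that $A'$ is a cycle over $N_0^+[\Gamma]$ and $K_*(N_0\rtimes\Gamma_0)=0$ for all finite subgroups $\Gamma_0$. Hence $K_*^\Gamma(\EG;N_0)=0$.

By Theorem \ref{mainsgn}, the class $[\chi_+(A')]$ lies in the image of $\mu_{N_0^+}=\mu_{N_0}\oplus\mu_\C$. It also lies in the summand $K_0(N_0\rtimes\Gamma)$, so it is zero. The same applies to $-A$. Therefore $j_*\sgn A=0$. For an odd cycle $U$, the same argument with $j(U)+1-j(1)$ gives $j_*\sgn U=0$. The theorem now follows from Lemmas \ref{factor} and \ref{rhocycle}.
\end{proof}

\section{Mappings from the surgery exact sequence}
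\label{secappl}

Let $f:M'\to M$ and $M\to B\Gamma$ be as in Theorem \ref{mainrho}, and write $[D_M]$ for the $K$-homology class of the signature operator.

\begin{cor}
\label{khom}
The classes $[D_{M'}]$ and $[D_M]$ have the same image in $K_n^\Gamma(\EG)[\frac12]$. If $M$ is aspherical and $\Gamma=\pi_1(M)$, then the Higson--Roe map from the structure set of $M$ to $K_{n+1}(D^*(\tilde M)^\Gamma)$ is zero, and $f_*[D_{M'}]=[D_M]$ in $K_n(M)[\frac12]$.
\end{cor}

\begin{proof}
After inverting $2$, the image of $\rho(f)$ in $K_n(M)$ is a unit multiple of $f_*[D_{M'}]-[D_M]$, by the main theorem of \cite{HR3}. Apply Theorem \ref{mainrho}. In the aspherical case $\tilde M$ is itself a model for $\EG$.
\end{proof}

For torsion-free $\Gamma$, the reduced version of $\mathcal S_*(\Gamma)$ is the geometric surgery group of $B\Gamma$, by the isomorphism of \cite{DG3}. The geometric class corresponding to $\rho(f)$ is then zero. So is its delocalized Chern character, for every smooth subalgebra of $C^*_r(\Gamma)$.

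For a unitary representation $\sigma:\Gamma\to U(k)$ and odd $n$, let $\rho_\sigma(M)=\eta_\sigma(M)-k\eta(M)$ be the relative $\eta$-invariant of the signature operator \cite{APS}.

\begin{theorem}
If $\Gamma$ is torsion-free, then $\rho_\sigma(M')=\rho_\sigma(M)$ for every $\sigma$.
\end{theorem}

\begin{proof}
By Corollary \ref{khom}, $M'$ and $M$ have the same higher signatures. The group $\Omega^{SO}_*(B\Gamma)\otimes\Q$ is a free module over $\Omega_*^{SO}\otimes\Q$ on lifts of a basis of $H_*(B\Gamma;\Q)$. Hence there is a compact oriented manifold $W$ over $B\Gamma$ with
$$\partial W=l\,(M'\sqcup-M)\sqcup\bigsqcup_iM_i\times X_i,\qquad l>0.$$
Here $M_i$ maps to $B\Gamma$, while $X_i$ has signature zero and dimension divisible by $4$.

Each piece of $\partial W$ bounds algebraically over $\C\Gamma$. For $M'\sqcup-M$ use the mapping cylinder of $f$. For $M_i\times X_i$ use the product of the chain complex of $M_i$ with the null-cobordism defined by a graded Lagrangian in $H_*(X_i;\C)$. With any flat coefficients, the homology of the boundary surjects onto that of the null-cobordism, so all twisted intersection forms of these null-cobordisms vanish. Glue them to $W$. The result is a closed algebraic Poincar\'e complex over $\C\Gamma$, which by Novikov additivity has the same twisted signatures as $W$.

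This complex is cobordant to an even cycle $A$ over $\C\Gamma$. By Theorem \ref{mainsgn}, $\sgn A=\mu(x)$ for some $x\in K_0(B\Gamma)$. Flat bundles have trivial rational Chern classes, so the index theorem shows that $\sigma_*\mu(x)$ is $k$ times the untwisted index of $x$. Thus $\operatorname{sign}_\sigma(W)=k\operatorname{sign}(W)$, and $\rho_\sigma(\partial W)=0$ by the signature theorem of \cite{APS}. Finally, $\rho_\sigma(M_i\times X_i)=\rho_\sigma(M_i)\operatorname{sign}(X_i)=0$.
\end{proof}

\section{Outlook}
\label{secout}

We have worked with the definition of $\rho(f)$ by Poincar\'e complexes. Related classes are constructed in \cite{PS2,WXY}; we have not carried out the comparison with them. The prime $2$ is inverted in Corollary \ref{khom} because it is inverted in the commutative diagram of \cite{HR3}.

The hypothesis in Theorem \ref{mainsgn} that the inverse is algebraic cannot be dropped. For an infinite torsion-free Kazhdan group with combinatorial Laplacian $L$ and small $\delta>0$, the element $\delta-L\in\C\Gamma$ is invertible in $C^*(\Gamma)$. Its positive projection is the Kazhdan projection, which is not in the image of assembly.

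Nothing here decides the injectivity of the maximal assembly map or the Borel conjecture. Corollary \ref{khom} does show that a smooth counterexample to the Borel conjecture could not be detected by the Higson--Roe invariant.

\end{document}
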